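\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The dimension of $p$-harmonic measure]{The dimension of $p$-harmonic measure below the conformal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an open set in $\R^n$, $n\geq3$, and let $u$ be a positive $p$-harmonic function vanishing on a portion of $\partial\Omega$. Akman, Lewis and Vogel conjectured that there is $p_0<n$ such that the measure $\Delta_pu$ has Hausdorff dimension at most $n-1$ for all $p\geq p_0$. We prove this conjecture, with no assumption on $\Omega$. In fact, for $p_0\leq p<n$ the measure is carried by a set of $\sigma$-finite $(n-1)$-dimensional Hausdorff measure.

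The main step concerns the $p$-harmonic potential $G$ of an arbitrary compact set. By the coarea formula, $\theta\int|\nabla G|^pG^{\theta-1}\dd x$ does not depend on $\theta>0$. We show that this quantity stays bounded as $\theta\to0$ when the power $p$ of the gradient is replaced by a suitable $b<p$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DP}, Devyver and Pinchover built an optimal Hardy weight for the $p$-Laplacian $\Delta_pu:=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ out of a single positive $p$-harmonic function $G$. Their key tool is a coarea formula. All level sets of $G$ carry the same flux, so that
\begin{equation}\label{coarea}
\int f(G)|\nabla G|^p\dd x=\mathrm{const}\cdot\int f(t)\dd t .
\end{equation}
Hence the energy of the ground state $G^{(p-1)/p}$ diverges logarithmically, and the cost of cutting it off can be made negligible. In this paper we apply this circle of ideas to the size of $p$-harmonic measure.

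Let $\Omega\subset\R^n$ be open, and let $B$ be a ball centered on $\partial\Omega$. Let $u\in W^{1,p}(\Omega\cap B)$ be positive and $p$-harmonic, and suppose that $\zeta u\in W_0^{1,p}(\Omega\cap B)$ for all $\zeta\in C_0^\infty(B)$. Extend $u$ by zero to $B$. Then $\mu_u:=\Delta_pu$ is a nonnegative measure on $\partial\Omega\cap B$, called the \emph{$p$-harmonic measure} associated with $u$. Its dimension $\dim\mu_u$ is the infimum of the Hausdorff dimensions of the Borel sets that carry it.

For $p=n=2$ the dimension is at most $1$, by the work of Makarov \cite{Mak}, Jones and Wolff \cite{JW}, and Wolff \cite{W93}. Following work of Lewis, Nystr\"om and Vogel on Reifenberg flat domains \cite{LNV}, this was extended to higher dimensions as follows.

\begin{theorem}[{\cite{ALV}}]\label{thm_ALV}
If $p>n$, then $\mu_u$ is carried by a set of $\sigma$-finite $\cH^{n-1}$ measure. The same holds for $p=n$ if $\partial\Omega\cap B$ is locally uniformly fat in the sense of $n$-capacity.
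\end{theorem}

Some restriction on $p$ is needed. When $n\geq3$, there are domains with $\dim\mu_u>n-1$ for $p=2$ \cite{W95,LVV}, for $1<p<2$, and for $p>2$ close to $2$ \cite{LNV}. In the introduction of \cite{ALV}, Akman, Lewis and Vogel proposed that the threshold is nevertheless not the conformal exponent $p=n$.

\begin{conjecture}[\cite{ALV}]\label{conj}
There is $p_0$ with $2<p_0<n$ such that $\dim\mu_u\leq n-1$ whenever $p\geq p_0$.
\end{conjecture}

To our knowledge, the bound $n-1$ was not known for any $p<n$. For general $p$, a theorem of Lewis gives $\dim\mu_u<n-c(p,n)$ (see \cite[Section~1]{ALV}), in analogy with Bourgain's theorem \cite{Bou}. For $p=2$, the bound $n-2/3$ was recently obtained in \cite{Gap}, and Badger and Jain \cite{BJ} obtained a bound below $n-1+e^{-2}$.

Our main result is the following.

\begin{theorem}\label{thm_main}
For every $n\geq3$ there is $p_0\in(2,n)$ with the following property. If $p_0\leq p\leq n$, then for every $\Omega$, $B$ and $u$ as above,
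\begin{equation}\label{density}
\limsup_{r\to0}\frac{\mu_u(B(x,r))}{r^{n-1}}>0\qquad\text{for $\mu_u$-almost every }x.
\end{equation}
In particular, $\mu_u$ is carried by a set of $\sigma$-finite $\cH^{n-1}$ measure, and Conjecture~\ref{conj} is true.
\end{theorem}

We deduce it from an integral estimate. Write $B_r:=B(0,r)$.

\begin{definition}
The \emph{potential} $G_K$ of a compact set $K\subset B_1$ is the minimizer of $\int_{B_6}|\nabla v|^p\dd x$ among all $v\in1+W_0^{1,p}(B_6)$ that vanish quasieverywhere on $K$.
\end{definition}

\begin{theorem}\label{thm_energy}
For every $n\geq3$ there are $p_0\in(n-\frac14,n)$ and $C>0$ with the following property. If $p_0\leq p\leq n$, there is $b\in(n-\frac14,p)$ such that
\begin{equation}\label{energy}
\theta\int_{B_6\cap\{G_K>0\}}|\nabla G_K|^b\,G_K^{\theta-1}\dd x\leq C
\end{equation}
for every compact $K\subset B_1$ and every $0<\theta\leq1$.
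\end{theorem}

For $b=p$, estimate \eqref{energy} is just \eqref{coarea}. For $b<p$, it says that little flux passes through places where $|\nabla G_K|$ is small.

The proof of Theorem~\ref{thm_ALV} rests on the fact that $\log|\nabla u|$ is a subsolution of the linearized equation. For every $p<n$ this fails, already for radial solutions. We use instead a coarea formula along the normal segments to the level sets. As in \cite{DP}, it reduces the problem to an inequality in one variable, and a logarithmically divergent integral pays for the cutoff.

\begin{remark}
The bound $n-1$ is attained for smooth domains. Our $p_0$ comes from a compactness argument and is not explicit. We do not determine the best $p_0$.
\end{remark}

\begin{remark}
Several other ingredients have known sources. Suprema of a solution over balls were used as subsolutions by Caffarelli \cite{Caf}. The comparison of Jacobians along normal segments is that of Heintze and Karcher \cite{HK}. The maximal function argument in Section~\ref{sec_dim} is the usual proof of Hardy's inequality outside a uniformly fat set, a theorem of Lewis \cite{Lew}. For $p=2$, conservation of flux and the normalized curvature of level sets also play a central role in \cite{BJ}.
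\end{remark}

The paper is organized as follows. Section~\ref{sec_prel} collects standard facts, and Section~\ref{sec_coarea} contains the coarea formula. In Section~\ref{sec_weight} we construct a weight and obtain \eqref{energy} up to a remainder, which is absorbed in Section~\ref{sec_pf}. Theorem~\ref{thm_main} is proved in Section~\ref{sec_dim}. The inequality in one variable is proved in the Appendix.

\section{Preliminaries}\label{sec_prel}

Throughout, $n\geq3$, $n-\frac14\leq p\leq n$, and
$$N:=n-1,\qquad q:=p-1,\qquad \beta:=\frac{n-p}{q},\qquad\text{so that}\quad \frac Nq=1+\beta\leq2 .$$
The letters $c,C$ denote positive constants depending only on $n$. Further dependence is shown by subscripts. We write $f\asymp g$ if $cg\leq f\leq Cg$.

We use freely the comparison principle, the strong maximum principle and the theory of $p$-capacity \cite{HKM}. Subsolutions are taken upper semicontinuous, and are then quasicontinuous. If $v\in W^{1,p}_{\mathrm{loc}}$ is a subsolution, then $\Delta_pv$ is a nonnegative measure which does not charge sets of zero capacity. By Caccioppoli's inequality,
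\begin{equation}\label{cacc}
0\leq v\leq\ell\ \text{ in }B(x,2r)\quad\Longrightarrow\quad(\Delta_pv)(B(x,r))\leq C\ell^qr^{n-p}.
\end{equation}
A $p$-harmonic function satisfies interior $C^{1,\alpha}$ estimates \cite{Tol}, and is smooth where its gradient does not vanish.

The potential $G_K$ is a subsolution in $B_6$, it is $p$-harmonic off $K$, and $0\leq G_K\leq1$. Comparison with the radial solution vanishing on $\partial B_1$ gives $\int_{B_6}|\nabla G_K|^p\leq C$ and
\begin{equation}\label{outer}
G_K\geq c\ \text{ in }B_6\setminus B_{3/2},\qquad|\nabla G_K|\leq C\ \text{ in }B_5\setminus B_{3/2}.
\end{equation}
The coarea formula \cite[Proposition~3.1]{DP} takes the form
\begin{equation}\label{flux}
\int_{\{G_K<\ell\}}|\nabla G_K|^p\dd x=\ell\int_{B_6}|\nabla G_K|^p\dd x\leq C\ell,\qquad0<\ell\leq1.
\end{equation}
For general $K$ this follows by testing the equation with $\min(G_K,\ell)-\ell G_K$.

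\begin{lemma}\label{lem_poinc}
Let $n-\frac12\leq s\leq p$. Let $f\in W^{1,p}(B(y,\rho))$ be quasicontinuous, with a zero on each sphere $\partial B(y,\rho')$, $\rho/2<\rho'<\rho$. Then
$$\int_{B(y,\rho)}|f|^s\dd x\leq C\rho^s\int_{B(y,\rho)}|\nabla f|^s\dd x .$$
\end{lemma}

\begin{proof}
Since $p>n-1$, a set of zero capacity misses almost every sphere. So on almost every sphere $f$ is its own continuous representative, and Morrey's inequality on that sphere applies. Integrating over $\rho'$ bounds the integral of $|f|^s$ over the shell. Poincar\'e's inequality in the ball completes the proof.
\end{proof}

\begin{definition}
A function $G$ is \emph{admissible} if $G=G_K+\delta$, where $0<\delta\leq1$ and $K\subset B_1$ is a finite union of closed balls.
\end{definition}

Admissible functions are continuous on $\overline{B_6}$. If finite unions of balls $K_i$ decrease to $K$, then $G_{K_i}\to G_K$ in $W^{1,p}$. By Fatou's lemma and \eqref{outer}, it is therefore enough to prove \eqref{energy} for admissible functions, with $B_3$ in place of $B_6$.

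\section{The coarea formula along normal segments}\label{sec_coarea}

Let $G$ be admissible. For $x\in B_4$ and $0<r<2$ set
$$M(x,r)=G_r(x):=\max_{\overline{B(x,r)}}G,\qquad\mu_r:=\Delta_pG_r .$$
Being a continuous supremum of translates of $G$, the function $G_r$ is a subsolution. Thus $\mu_r\geq0$.

On $\Omega_*:=\{y\in B_6\setminus K:\nabla G(y)\neq0\}$ let $e:=\nabla G/|\nabla G|$. Let $\kappa_1,\dots,\kappa_N$ be the eigenvalues of the form $-D^2G/|\nabla G|$ on $e^\perp$, and put
$$H:=\sum\kappa_i,\qquad J(y,r):=\prod(1+r\kappa_i).$$
The equation $\Delta_pG=0$ reads $qG_{ee}=H|\nabla G|$. Let $L(y)>0$ be the supremum of those $r$ for which $B(y-re(y),r)\subset B_6\cap\{G\leq G(y)\}$. For $r<L(y)$ we have $1+r\kappa_i>0$. By the concavity of $\kappa\mapsto\kappa/(1+r\kappa)$,
\begin{equation}\label{HK}
H>-\frac Nr,\qquad\frac{\partial_rJ}{J}\leq\frac{NH}{N+rH}\leq\min\Big(H,\frac Nr\Big).
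\end{equation}

\begin{lemma}\label{lem_M}
\begin{enumerate}
\item[(a)] $M$ is locally Lipschitz, $|\nabla_xM|\leq\partial_rM$ a.e., and $r^{1+\beta}\partial_rM$ is nondecreasing in $r$. In particular,
\begin{equation}\label{slope}
\partial_r^+M(x,r)\leq4\,\frac{M(x,r')-M(x,r)}{r'-r},\qquad r<r'\leq2r .
\end{equation}
\item[(b)] If $M(x,r)>G(x)$, then every maximum point $y$ of $G$ in $\overline{B(x,r)}$ lies in $\Omega_*$, and
$$x=y-re(y),\qquad r\leq L(y),\qquad\partial_r^-M\leq|\nabla G(y)|\leq\partial_r^+M .$$
Also $\nabla_xM=\nabla G(y)$ and $\partial_r^2M\geq G_{ee}(y)$, whenever these derivatives exist.
\item[(c)] If $G_r$ is $\Lambda$-Lipschitz in a ball, then $D^2G_r\geq-2\Lambda/r$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Comparison with radial solutions in annuli shows that $M(x,\cdot)$ is a convex function of $\int_1^rs^{-1-\beta}\dd s$. Moreover, $M(x',r)\leq M(x,r+|x-x'|)$.

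(b) By (a), $\partial_r^-M(x,r)>0$. Hence $|y-x|=r$, and $y\notin K$. The function $s\mapsto G(x+s(y-x)/r)$ touches $M(x,\cdot)$ from below at $s=r$, and $G(\cdot+y-x)$ touches $G_r$ from below at $x$. The assertions follow.

(c) It suffices to find at each $x$ a $C^2$ function that touches $G_r$ from below and has Hessian at least $-2\Lambda/r$ at $x$. If $M(x,r)=G(x)$, take a constant. Otherwise, let $y$ be as in (b), and write $z=z_1e+z'$ with $z'\perp e$. Then
$$G_r(x+z)\geq G\Big(y+\big(z_1+\sqrt{r^2-|z'|^2}-r\big)e\Big).$$
The Hessian of the right side at $z=0$ has the eigenvalues $-|\nabla G(y)|/r$ and $G_{ee}(y)\geq-2|\nabla G(y)|/r$. Finally, $|\nabla G(y)|\leq\Lambda$.
\end{proof}

A \emph{state} is a triple $(x,r,V)$ with $\partial_r^-M(x,r)\leq V\leq\partial_r^+M(x,r)$. To a state we attach the scale invariant number
$$t:=rV/M(x,r).$$
In integrals with respect to $\dd x\dd r$ we have $V=\partial_rM$.

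\begin{proposition}\label{pro_coarea}
For every nonnegative Borel function $f$ vanishing outside $B_4\times(0,1)$,
\begin{equation}\label{needle}
\iint_{\{V>0\}}f\dd x\dd r=\int_{\Omega_*}\int_0^{L(y)}f(y-re(y),r)\,J(y,r)\dd r\dd y .
\end{equation}
\end{proposition}

\begin{proof}
The smooth map $(y,r)\mapsto(x,r):=(y-re(y),r)$ has Jacobian $J$. Let $r<L(y)$. By the strong maximum principle, $M(x,r)=G(y)>G(x)$. Any other maximum point in $\overline{B(x,r)}$ would be an interior maximum point in a larger ball, which Lemma~\ref{lem_M}(b) excludes. So the map is injective on $\{r<L(y)\}$, and $V>0$ on its image. By the same lemma, the image of $\{r\leq L(y)\}$ contains almost all of $\{V>0\}$. The graph of $L$ is a null set, so \eqref{needle} is the change of variables formula.
\end{proof}

Thus $y$ and $H$ are defined as functions of $(x,r)$ almost everywhere on $\{V>0\}$. We set $H:=0$ where $V=0$. By Lemma~\ref{lem_M}, for almost every $x$ the measure
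$$\mathrm d_rV-q^{-1}HV\dd r$$
is nonnegative. We lift it to a measure $\cS_x$ on states, replacing each atom by the length measure on the segment $\partial_r^-M\leq V\leq\partial_r^+M$. Let $\cS:=\int\cS_x\dd x$. For a $C^1$ function $\Psi(r,M,V)$, the chain rule for functions of bounded variation gives
\begin{equation}\label{chain}
\Big[\Psi\Big]_{r_1}^{r_2}=\int_{r_1}^{r_2}\Big(\Psi_r+V\Psi_M+\frac{HV}{q}\Psi_V\Big)\dd r+\int_{r_1}^{r_2}\Psi_V\dd\cS_x ,
\end{equation}
with one-sided values at the endpoints. We also note that
\begin{equation}\label{absH}
|H|V\dd r\leq q\,\mathrm d_rV+2NV\,\frac{\mathrm dr}r .
\end{equation}

For $y\in\Omega_*$ define
$$\pi_y:=(HJ-\partial_rJ)\one_{\{r<L(y)\}}\dd r+J(y,L(y))\,\delta_{L(y)} .$$
Let $\nu'$ be the image of $|\nabla G(y)|^q\dd\pi_y(r)\dd y$ under the map $(y,r)\mapsto(y-re(y),r,|\nabla G(y)|)$. We shall work with two measures on states:
$$\nu:=qV^{q-1}\cS+\nu',\qquad\nu^+:=qV^{q-1}\cS+V^q\frac{rH_+^2}{N+rH_+}\dd x\dd r .$$
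By \eqref{HK} and \eqref{needle}, $0\leq\nu^+\leq\nu$.

\begin{proposition}\label{pro_nu}
The projection of $\nu$ to $B_4\times(0,1)$ is $\mathrm d\mu_r(x)\dd r$. If $Q\subset B_4\times(0,1)$ is compact and $\eta>0$, then
\begin{equation}\label{smallV}
\nu\{(x,r)\in Q,\ V\leq\eta\}\leq C_Q\,\eta^q .
\end{equation}
\end{proposition}

\begin{proof}
Let $0\leq\varphi\in C_0^\infty(B_4\times(0,1))$, and let $F\in C^1$ be nondecreasing with $F(0)=0$. Along a segment, $-e\cdot\nabla_x\varphi=\frac{\mathrm d}{\mathrm dr}\varphi(y-re,r)-\partial_r\varphi$. Integrate the first term by parts at fixed $y$, using \eqref{needle}, and the second at fixed $x$, using \eqref{chain}. This gives
\begin{multline*}
-\iint F(V)\,e\cdot\nabla_x\varphi\dd x\dd r=\int\varphi F'(V)\dd\cS\\
+\int_{\Omega_*}\Big[F\varphi J\big|_{r=L}+\int_0^L\varphi\Big(\frac{VF'}{q}HJ-F\,\partial_rJ\Big)\dd r\Big]\dd y .
\end{multline*}
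For $F=V^q$ this is the first assertion. Next choose $F$ with $F=V^q$ on $[0,\eta]$ and $0\leq VF'\leq qF\leq C\eta^q$. By \eqref{HK}, the expression in parentheses is at least $-NFJ/r$. The left side is at most $C_\varphi\eta^q$, and \eqref{smallV} follows.
\end{proof}

For smooth functions the measure $\mu_r$ is easy to compute. We write $v_r(x):=\max_{\overline{B(x,r)}}v$.

\begin{lemma}\label{lem_smooth}
Let $v$ be $p$-harmonic, with nonvanishing gradient, near $\overline{B(x,r)}$. Suppose that it has a unique maximum point $y$ in this ball, and that $r|D^2v(y)|\leq|\nabla v(y)|/2$. Then $v_r$ is smooth near $x$, $|D^2v_r(x)|\leq C|D^2v(y)|$, and
$$\Delta_pv_r(x)\asymp r\,|\nabla v(y)|^{p-3}|D^2v(y)|^2 .$$
\end{lemma}

\begin{proof}
Let $S:=D^2v(y)$ and $s:=r/|\nabla v(y)|$, and let $\Pi$ be the projection onto $\nabla v(y)^\perp$. We have $\nabla v_r(x)=\nabla v(y)$ and $\partial x/\partial y=I-s\Pi S$. Hence
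$$D^2v_r(x)=S(I-s\Pi S)^{-1}=S+s\,S\Pi(I-s\Pi S\Pi)^{-1}\Pi S .$$
The equation for $v$ shows that the first term does not contribute to $\Delta_pv_r$, and that $|\Pi S|\asymp|S|$.
\end{proof}

\section{The construction of the weight}\label{sec_weight}

Put $\tau:=10^{-7}/n$. Fix a smooth nonincreasing function $\omega$ with $\omega=1$ on $[0,2\tau]$ and $\omega=0$ on $[4\tau,\infty)$. For $0<\eps<\sigma<\tau$ define
\begin{equation}\label{psi}
\psi(t):=\frac{\exp(t)\,\omega(t)}{(\eps+t)^2(\sigma+t)},\qquad g(t):=t^{-2}\one_{[\sigma,\tau]}(t),
\end{equation}
and
\begin{equation}\label{defb}
\gamma:=N\,\frac{\int_0^\infty t\psi\dd t}{\int_0^\infty\psi\dd t},\qquad b:=p-\frac{\gamma}{1+\beta}.
\end{equation}
For fixed $\sigma$, the number $\gamma$ is comparable to $\eps|\log\eps|$ as $\eps\to0$. In this section we assume that
\begin{equation}\label{param}
\sigma\leq\sigma_0(n),\qquad\eps\leq\eps_0(n,\sigma),\qquad n-\eps\leq p\leq n,\qquad0<\theta\leq1,
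\end{equation}
with $\sigma_0$ and $\eps_0$ small enough. In particular $n-b\leq\sigma/2$. Since $n\geq3$, logarithmic differentiation gives
\begin{equation}\label{mono}
b\psi+t\psi'\geq\Big(b-3+t+\frac{\sigma}{\sigma+t}\Big)\psi\geq\Big(t+\frac\sigma2\Big)\psi\qquad\text{on }[0,2\tau].
\end{equation}

The next lemma treats a segment along which all the $\kappa_i$ are equal. It is proved in the Appendix.

\begin{lemma}\label{lem_1D}
Assume \eqref{param}. Let $k\in\R$, $h:=(1+\beta)k$, and
$$X(t):=(1+tk)_+,\qquad P(t):=(\theta-1+bh)\psi(t)+(1+th-t)\psi'(t).$$
Then for every $s>0$ with $1+sk\geq0$,
\begin{equation}\label{oneD}
E:=\psi(0)+\int_0^sPX^N\dd t\geq c\big(\theta+\Gamma+|\log\sigma|\one_{\{k\leq-1\}}\big)-CR,
\end{equation}
where
$$\Gamma:=Nk^2\int_0^sg\,tX^{N-1}\dd t+g(s)X(s)^N,\qquad R:=Nk_+^2\int_0^s\one_{[\tau,4\tau]}\,tX^{N-1}\dd t .$$
\end{lemma}

Let $G$ be admissible. By \eqref{outer} we can fix $r_0=r_0(n)\leq10^{-3}$ such that
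\begin{equation}\label{quiet}
t<\tau\qquad\text{and}\qquad M(x,20r)<4M(x,r)
\end{equation}
whenever $2\leq|x|<4$ and $r\leq r_0$. As $G$ is uniformly continuous and bounded away from zero, \eqref{slope} gives $r_G>0$ such that \eqref{quiet} also holds for all $x\in B_4$ and $r\leq r_G$.

On $\Omega_*$ put
$$m:=G^{\theta-1}|\nabla G|^b,\qquad\varrho:=G/|\nabla G|,\qquad h:=\varrho H/q,$$
and let $m:=0$ elsewhere. On states put $W:=M^{\theta-1}V^{b-q}$. We define the \emph{dissipation} and the \emph{remainder} by
\begin{align*}
\cD&:=\int_{B_{5/2}\times(0,r_0)}Wg(t)\dd\nu+|\log\sigma|\int_{B_{5/2}\cap\{h\leq-2\}}m\dd y,\\
\cR&:=\int_{B_2\times(0,r_0)}W\one_{[\tau,4\tau]}(t)\dd\nu^+ .
\end{align*}
Only radii $r\geq r_G$ contribute to $\cR$, so $\cR<\infty$.

\begin{proposition}\label{pro_basic}
Assume \eqref{param}. For every admissible $G$,
$$\theta\int_{B_3}m\dd y+\cD\leq C\,\cR+C_{\sigma,\eps}.$$
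\end{proposition}

\begin{proof}
We apply \eqref{chain} on $(r_1,r_0)$ to $\Psi:=M^{\theta-1}V^b\psi(t)$. The first integrand in \eqref{chain} vanishes where $V=0$. Elsewhere it equals $\Phi:=m(y)P(t)/\varrho(y)$, where $t=r/\varrho(y)$ and $P$ corresponds to $h=h(y)$. By \eqref{mono},
\begin{equation}\label{PsiV}
\Psi_V=WV^{q-1}(b\psi+t\psi')\geq WV^{q-1}\big(c\,g(t)-C\one_{[2\tau,4\tau]}(t)\big).
\end{equation}
Since $\Psi\leq C_{\sigma,\eps}$ at $r=r_0$, integration in $x$ gives
$$\int_{B_3}\Psi|_{r=r_1}\dd x+\iint_{B_3\times(r_1,r_0)}\Phi\dd x\dd r+\int_{B_3\times(r_1,r_0)}\Psi_V\dd\cS\leq C_{\sigma,\eps}.$$

In the second integral we replace the condition $x\in B_3$ by $y\in B_3$. This affects only pairs with $r\geq d(x):=\big||x|-3\big|$. For these, $|\Phi|\leq C_{\sigma,\eps}(1+|H|V)$ by \eqref{outer}. By \eqref{absH}, $\int_{d(x)}^{r_0}|H|V\dd r\leq C|\log d(x)|$, which is integrable in $x$. So the replacement costs at most $C_{\sigma,\eps}$.

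Now use \eqref{needle}, write $J$ as a function of $t$, and let $r_1\to0$. On $\Omega_*$ we have $\Psi\to\psi(0)m$. With $T:=\min(L,r_0)/\varrho$, we obtain
\begin{equation}\label{pre}
\int_{B_3}m\Big(\psi(0)+\int_0^TPJ\dd t\Big)\dd y+\int_{B_3\times(0,r_0)}\Psi_V\dd\cS\leq C_{\sigma,\eps}.
\end{equation}
To justify the limit, put $k:=\varrho H/N=h/(1+\beta)$, so that $J\leq X^N$. The terms with $t\geq2\tau$ have $r\geq r_G$, and are absolutely integrable by \eqref{absH}. On $[0,2\tau]$, \eqref{mono} shows that $P\geq0$ unless $h\leq C_{\sigma,\eps}$. Hence $\int_0^{2\tau}P_-X^N\dd t\leq C_{\sigma,\eps}$ for every $k$. As $m\in L^1$, Fatou's lemma applies.

By \eqref{HK}, $J/X^N$ is nonincreasing on $[0,T)$. So there is a probability measure $\alpha$ on $(0,T]$ such that
$$J(t)\one_{\{t<T\}}=\int X(t)^N\one_{\{t<s\}}\dd\alpha(s).$$
We integrate \eqref{oneD} with respect to $\alpha$. The left side becomes the parenthesis in \eqref{pre}. In the variable $t$, and for $r<r_0$, the measure $\pi_y$ equals $NkJ\one_{\{t<T\}}\dd t-\mathrm d(J\one_{\{t<T\}})$. This is linear in $J\one_{\{t<T\}}$, and therefore
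$$\int\Gamma\dd\alpha\geq\int_{\{r<r_0\}}g(t)\dd\pi_y,\qquad\int R\dd\alpha=\int_0^{\varrho T}\one_{[\tau,4\tau]}(t)\frac{rH_+^2}{N+rH_+}J\dd r .$$
Insert this and \eqref{PsiV} into \eqref{pre}. Since $h\leq-2$ implies $k\leq-1$, and $t\geq\tau$ forces $x\in B_2$, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm_energy}}\label{sec_pf}

The theorem follows from the next estimate, in which $\eps$ plays no role.

\begin{proposition}\label{pro_absorb}
For every $\eta>0$ there is $\sigma_1=\sigma_1(n,\eta)>0$ such that $\cR\leq\eta\,\cD$ whenever $\sigma\leq\sigma_1$, $n-\sigma\leq b<p\leq n$, $0<\theta\leq1$, and $G$ is admissible.
\end{proposition}

Indeed, let $C$ be the constant in Proposition~\ref{pro_basic} and take $\eta:=1/C$. Fix $\sigma\leq\min(\sigma_0,\sigma_1)$, then $\eps\leq\eps_0$, and put $p_0:=n-\eps$. Since $\cR$ is finite, so is $\cD$. The two propositions give $\theta\int_{B_3}m\leq C_{\sigma,\eps}$, as required.

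We prove Proposition~\ref{pro_absorb} in four parts: localization, rigidity, an estimate near affine functions, and summation.

\subsection{Localization}
Let $(x,r)\in B_{9/4}\times(0,r_0)$, and put $\lambda(s):=\min(s,1/s)$. Define $\cD(x,r)$ like $\cD$, with the following changes. The first integral is taken over $B(x,100r)\times(0,r)$, with the extra factor $\lambda(rV/M)$. The second is taken over $B(x,100r)\cap\{h\leq-2\}$, with the extra factor $\lambda(r/\varrho)$. In both factors $r$ is the fixed radius. Let $\cR(x,r)$ be the part of $\cR$ that comes from $B(x,r/4)\times(5r/4,3r/2)$. By Fubini's theorem,
\begin{equation}\label{fubini}
\iint\cD(x,r)\frac{\mathrm dx\dd r}{r^{n+1}}\leq C\cD,\qquad\iint\cR(x,r)\frac{\mathrm dx\dd r}{r^{n+1}}=c\,\cR .
\end{equation}

\begin{definition}
The pair $(x,r)$ is \emph{calm} if $M(x,r/2)\geq(1-10^{-4})M(x,r)$. It is \emph{exposed} if it is calm and $M(x,20r)\geq4M(x,r)$.
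\end{definition}

Put $a:=b-1+\theta$, and let $\cE$ be the measure $M^ar^{-b-1}\dd x\dd r$ restricted to the exposed pairs in $B_4\times(0,r_0)$. By \eqref{quiet}, it is finite and carried by $B_2\times(r_G,r_0)$.

To \emph{normalize} at $(x,r)$ means to replace $G$ by $G(x+r\,\cdot)/M(x,r)$. The pair becomes $(0,1)$, and $\cD(x,r)$, $\cR(x,r)$ and $\cE$ are all divided by $M(x,r)^ar^{n-b}$. The results of Section~\ref{sec_coarea} remain valid on the rescaled domain.

\begin{lemma}\label{lem_calm}
If $\cR(x,r)>0$, then $(x,r)$ is calm and $\cR(x,r)\leq CM(x,r)^ar^{n-b}$.
\end{lemma}

\begin{proof}
Normalize at $(x,r)$, and let $(x',r',V)$ be a state that contributes to $\cR(0,1)$. By Lemma~\ref{lem_M}(a), $\partial_rM(x',\cdot)\leq36V$ on $(1/4,r')$. Thus
$$M(0,1/2)\geq M(x',1/4)\geq(1-144\tau)M(x',r'),\qquad M(x',r')\geq M(0,1)=1 .$$
So the pair is calm, and $M\asymp1$ and $V\asymp1$ on all such states.

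Choose a smooth $\chi$ with $0\leq\chi'\leq1$, $\chi'=1$ on $[0,4\tau]$ and $\chi'=0$ on $[1,\infty)$. Apply \eqref{chain} to $\chi(t)$ on $(5/4,3/2)$, and use $H\geq-N/r$. We get
$$\int\chi'(t)\frac rM\big(\mathrm d\cS_{x'}+H_+V\dd r\big)\leq C .$$
Since $\nu^+\leq CV^{q-1}(\cS+H_+V\dd x\dd r)$, integration in $x'$ gives $\cR(0,1)\leq C$.
\end{proof}

\subsection{Rigidity}
By a \emph{test sequence} we mean a sequence of admissible functions $G^i$, each normalized at a calm pair, with parameters $\sigma_i\to0$, $n-\sigma_i\leq b_i<p_i\leq n$ and $0<\theta_i\leq1$, such that $\sup_i\cD^i(0,1)<\infty$.

\begin{lemma}\label{lem_rigid}
Let $U$ be a connected open set with $B_1\subset U\subset B_{60}$. Let $(G^i)$ be a test sequence which is locally uniformly bounded in $U$. Then, along a subsequence,
$$M^i(x,r)\to A(x)+r|\nabla A|$$
locally uniformly in $\widehat U:=\{(x,r):r>0,\ \overline{B(x,r)}\subset U\}$. Here $A$ is affine, $|\nabla A|\leq2\cdot10^{-4}$, and $0.9\leq A\leq1.1$ in $B_{60}$.
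\end{lemma}

\begin{proof}
In this proof constants may depend on the sequence, but not on $i$. By Lemma~\ref{lem_M}(a) we may assume that $M^i\to M^\infty$ locally uniformly in $\widehat U$. Put $v:=\lim_{r\downarrow0}M^\infty(\cdot,r)$. The identity $M^i(x,r+s)=\max_{\overline{B(x,r)}}M^i(\cdot,s)$ passes to the limit. Letting $s\downarrow0$ gives $M^\infty(\cdot,r)=v_r$.

\smallskip\noindent\emph{Step 1: $v^3$ is locally Lipschitz.}
By Lemma~\ref{lem_M}, $\partial_r^2(M^3)\geq3MV^2(h+2)$ in the sense of distributions, where $h=h(y)$. Where $h\leq-2$, \eqref{HK} gives $t|h|\leq2$, $t\leq1$ and $J\leq1$. So the negative part of $3MV^2(h+2)$ is at most $6M^2V/r$. By \eqref{needle}, its integral over a compact set $Q\subset\widehat U$ is at most
$$C_Q\int_{Y_i}(G^i)^2|\nabla G^i|\dd y,\qquad Y_i:=\{y\in Y:h\leq-2,\ |\nabla G^i|\leq C_QG^i\},$$
where $Y\subset U$ is compact. The integrand is bounded on $Y_i$. It tends to zero in measure there, because
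$$\int_{Y_i}\lambda(1/\varrho)\,m\dd y\leq\frac{\cD^i(0,1)}{|\log\sigma_i|}\to0 .$$
Hence $M^\infty(x,\cdot)^3$ is convex. It follows that, locally,
$$v(x')^3\leq M^\infty(x,|x-x'|)^3\leq v(x)^3+C|x-x'| .$$

\smallskip\noindent\emph{Step 2: $v$ is affine near every point $z$ with $v(z)>0$.}
Near $z$ the function $v$ is Lipschitz and bounded below. By \eqref{slope}, there are $\rho\in(0,1)$ and $\Lambda$ with the following property. For each $\rho'>0$ and all large $i$, every state over $B(z,\rho)\times(\rho',\rho)$ satisfies
$$\Lambda^{-1}\leq M^i\leq\Lambda,\qquad V\leq\Lambda,\qquad t\leq\tau .$$
If also $t\geq\sigma_i$, then
$$\lambda(V/M^i)\,Wg(t)\geq c\,V^{b_i-p_i}r^{-2}\geq c\,r^{-2},$$
with $c$ independent of $\rho'$. By \eqref{smallV}, the $\nu$-measure of the states with $t<\sigma_i$ tends to zero. By Lemma~\ref{lem_M}(c), $\nabla G^i_r\to\nabla v_r$ boundedly and almost everywhere, so $\mu_r^i\to\Delta_nv_r$ weakly. Proposition~\ref{pro_nu} therefore yields
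\begin{equation}\label{dini}
\int_0^\rho(\Delta_nv_r)(B(z,\rho))\,\frac{\mathrm dr}{r^2}<\infty .
\end{equation}

In particular $(\Delta_nv_r)(B(z,\rho))\to0$ along a sequence $r\to0$. The functions $v_r$ are uniformly Lipschitz near $z$ and converge uniformly to $v$. Testing with a cutoff times $v_r-v$ shows that the gradients converge in $L^n_{\mathrm{loc}}$. Thus $v$ is $n$-harmonic near $z$.

Suppose that $\nabla v\neq0$ and $D^2v\neq0$ at some point near $z$. Then Lemma~\ref{lem_smooth} gives $(\Delta_nv_r)(B(z,\rho))\geq cr$ for small $r$, which contradicts \eqref{dini}. So the continuous field $\nabla v$ is locally constant where it is not zero. Hence it is constant near $z$.

\smallskip\noindent\emph{Step 3.}
We have $v\leq1$ in $B_1$, and $v(z)\geq1-10^{-4}$ for some $z\in\overline{B_{1/2}}$. Let $A$ be the affine function that equals $v$ near $z$. By Step 2, $v=A$ on the component of $U\cap\{A>0\}$ containing $z$. This component contains $B_1\cap\{A>0\}$, so $A\leq1$ in $B_1$. The stated bounds on $A$ follow. In particular $A>0$ in $U$, and so $v=A$ in $U$.
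\end{proof}

\subsection{An estimate near affine functions}

\begin{lemma}\label{lem_flat}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $G$ be a positive multiple of a normalized admissible function, and let $0<\rho\leq1$. Suppose that $|\nabla G_\rho-e_0|\leq\eta_0$ a.e.\ in $B_{12}$, where $e_0$ is a unit vector. Then for $0<r\leq1\leq r'\leq2$,
$$\mu_{\rho+r'}(B_1)\leq C\big(r^{-1}\mu_{\rho+r}(B_{12})+r^{-2}\mu_\rho(B_{12})\big).$$
\end{lemma}

\begin{proof}
Choose a smooth function $F$ on $\R^n$ with $c\leq D^2F\leq C$ and $F(\xi)=|\xi|^p/p$ near $e_0$, with all bounds uniform in $p$. Let $v\in G_\rho+W_0^{1,2}(B_{12})$ solve $\operatorname{div}DF(\nabla v)=0$. By comparison, $v\geq G_\rho$, and $v$ is within $C\eta_0$ of an affine function with gradient $e_0$. The De Giorgi--Nash and Schauder estimates give
$$|\nabla v-e_0|+|D^2v|\leq C\eta_0\qquad\text{in }B_{11}.$$
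For small $\eta_0$, the function $v$ is therefore $p$-harmonic in $B_{11}$.

Put $I:=\mu_\rho(B_{12})$. Testing the difference of the two equations with $\min(v-G_\rho,\ell)$ shows that this function has Dirichlet integral at most $C\ell I$. By Sobolev's inequality, $|\{v-G_\rho>\ell\}|\leq C(I/\ell)^{n/(n-2)}$. Hence
\begin{equation}\label{L1}
\int_{B_{12}}(v-G_\rho)\dd x\leq CI .
\end{equation}

Let $0<s\leq2$ and $x\in B_9$. The maximum point $y$ of $v$ in $\overline{B(x,s)}$ solves $y=x+s\nabla v(y)/|\nabla v(y)|$. So it is unique, and $x\mapsto y$ is injective with Jacobian close to $1$. By Lemma~\ref{lem_smooth},
\begin{equation}\label{smoothdouble}
(\Delta_pv_{r'})(B_2)\leq C\int_{B_4}|D^2v|^2\dd y\leq Cr^{-1}(\Delta_pv_r)(B_6).
\end{equation}

Let $w:=v_s-G_{\rho+s}$. Then $0\leq w(x)\leq(v-G_\rho)(y)$, so $\int_{B_9}w\leq CI$ by \eqref{L1}. As a supremum of translates of $G_\rho$, the function $G_{\rho+s}$ satisfies $|\nabla G_{\rho+s}-e_0|\leq\eta_0$. Thus $|\nabla w|\leq C\eta_0$, and $D^2w\leq C/s$ by Lemmas~\ref{lem_M}(c) and~\ref{lem_smooth}. Evaluating the nonnegative function $w$ at $x-cs\nabla w(x)$, we find that $|\nabla w|^2\leq Cw/s$ a.e.\ in $B_8$. Now
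$$DF(\nabla v_s)-DF(\nabla G_{\rho+s})=D^2F(\nabla v_s)\nabla w+O(|\nabla w|^2),$$
and the matrix $D^2F(\nabla v_s)$ is Lipschitz with constant at most $C$. Integrating the linear term by parts, we obtain
$$\Big|\int\varphi\dd\mu_{\rho+s}-\int\varphi\,\Delta_pv_s\dd x\Big|\leq C_\varphi\frac Is,\qquad\varphi\in C_0^\infty(B_8).$$
Use this with $s=r'$ and with $s=r$, for fixed cutoff functions, and combine with \eqref{smoothdouble}.
\end{proof}

\subsection{Summation}

\begin{lemma}\label{lem_local}
Let $\eta>0$ and $0<\rho\leq1/20$. If $\sigma$ is small enough in terms of $n$, $\eta$ and $\rho$, and $n-\sigma\leq b<p\leq n$, then the following hold.
\begin{enumerate}
\item[(a)] If $(x,r)$ is not exposed, then $\cR(x,r)\leq\eta\,\cD(x,r)$.
\item[(b)] If $(x,r)$ is exposed, then, with $C_1=C_1(n)$,
$$M(x,r)^ar^{n-b}\leq\eta\,\cD(x,r)+C_1\rho^{1/4}\,\cE\big(B(x,50r)\times(\rho r,2\rho r)\big).$$
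\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the assertion fails along a sequence $\sigma_i\to0$, and normalize. By Lemma~\ref{lem_calm} we obtain a test sequence, with $G^i\leq4$ in $B_{20}$. Apply Lemma~\ref{lem_rigid} with $U=B_{20}$. The semiconvexity in Lemma~\ref{lem_M}(a) and (c) implies that $V\to|\nabla A|$ and $\nabla G^i_r\to\nabla A$, uniformly over compact subsets of $\widehat U$. Since $\cR^i(0,1)>0$, we have $|\nabla A|\asymp1$.

Fix a small $\zeta>0$. For large $i$, Proposition~\ref{pro_nu} gives
$$I:=\int_{\zeta^5}^\zeta\mu^i_s(B_{12})\frac{\mathrm ds}{s^2}\leq C\,\cD^i(0,1).$$
Choose $s_1\in[\zeta^5,2\zeta^5]$ and $s_2\in[\zeta^2,\zeta]$ such that
$$\mu^i_{s_1}(B_{12})\leq2\zeta^5I,\qquad\mu^i_{s_2}(B_{12})\leq\frac{s_2I}{|\log\zeta|}.$$
Apply Lemma~\ref{lem_flat} to $G^i/|\nabla A|$, with $s_1$ and $s_2-s_1$ in the roles of $\rho$ and $r$. It gives $\mu^i_s(B_1)\leq CI/|\log\zeta|$ for $5/4\leq s\leq3/2$. Since $\nu^+\leq\nu$,
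$$\cR^i(0,1)\leq\frac{C}{|\log\zeta|}\,\cD^i(0,1).$$
For small $\zeta$ this is a contradiction.

(b) If the assertion fails along a sequence $\sigma_i\to0$, we again obtain a test sequence. Passing to a subsequence, the sets $(\{G^i\geq8\}\cap\overline{B_{60}})\cup\partial B_{60}$ converge in the Hausdorff metric to a set $F$ disjoint from $B_1$. Let $U$ be the component of $B_{60}\setminus F$ containing $B_1$, and apply Lemma~\ref{lem_rigid}.

Since $M^i(0,20)\geq4$, the set $F$ meets $\overline{B_{20}}$. So $M^i(0,21)\geq8$ for large $i$. By the maximum principle, $F$ meets $\partial B_s$ for every $s\in[21,60]$. Consider in $B_{50}$ the Lipschitz function
$$f:=\one_U\min\Big\{1,\Big(\frac{\dist(\cdot,F)}{5\rho}-1\Big)_+\Big\}.$$
It equals $1$ in $B_{1/2}$ and vanishes on $F$. Its gradient is at most $1/\rho$, and vanishes outside
$$Z:=\{x\in U\cap B_{50}:5\rho\leq\dist(x,F)\leq10\rho\}.$$
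Lemma~\ref{lem_poinc} with $s=n-\frac12$ gives $|Z|\geq c\rho^{n-1/2}$.

The set $Z\times(\rho,2\rho)$ is relatively compact in $\widehat U$. So for large $i$, each pair $(x,r)$ in it is calm and has $1/2\leq M^i(x,r)\leq2$. Also $M^i(x,20r)\geq8$, so the pair is exposed. Therefore
$$\cE^i\big(B_{50}\times(\rho,2\rho)\big)\geq c\rho^{n-1/2-b_i}\geq c\rho^{-1/4}.$$
This is a contradiction if $C_1:=1/c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro_absorb}]
Integrate Lemma~\ref{lem_local}(b) over the exposed pairs with respect to $r^{-n-1}\dd x\dd r$. By \eqref{fubini} and Fubini's theorem, the total mass of $\cE$ satisfies
$$\|\cE\|\leq C\eta\,\cD+C\rho^{1/4}\|\cE\| .$$
Fix $\rho=\rho(n)$ with $C\rho^{1/4}\leq1/2$. Since $\|\cE\|$ is finite, $\|\cE\|\leq C\eta\cD$. Now \eqref{fubini} and Lemmas~\ref{lem_calm} and~\ref{lem_local}(a) give $\cR\leq C\eta\cD+C\|\cE\|\leq C\eta\cD$. As $\eta$ is arbitrary, the proposition is proved, and with it Theorem~\ref{thm_energy}.
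\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_dim}

Let $p$ and $b$ be as in Theorem~\ref{thm_energy}. We first treat potentials, and then pass to the general case by comparison.

\subsection{Potentials}
Let $K\subset B_1$ be any compact set. Let $G:=G_K$, extended by $1$ outside $B_6$, and let $\mu$ be the measure $\Delta_pG$ in $B_6$. For $j\geq0$ put
$$F_j:=\{G\geq2^{-j}\},\qquad d_j(x):=\dist(x,F_j).$$
By the maximum principle, every sphere centered in $F_j$ meets $F_j$. Fix $\Lambda\geq1$.

\begin{lemma}\label{lem_far}
Let $A_j:=\{x\in K:d_j(x)>\Lambda2^{-j},\ d_{j-1}(x)\leq8d_j(x)\}$. Then
$$\sum_{j=1}^l\mu(A_j)\leq C\Lambda^{b-p}\,l\qquad\text{for all }l\geq1 .$$
\end{lemma}

\begin{proof}
Put $\ell:=2^{-j}$, $f:=\min\{(2\ell-G)_+,\ell\}$ and $s:=n-\frac12$. Let $x\in A_j$ and $d:=d_j(x)$. Then $f=\ell$ in $B(x,d)$, and $f=0$ on $F_{j-1}$. Apply Lemma~\ref{lem_poinc} in the ball of radius $9d$ about a point of $F_{j-1}$ nearest to $x$. It shows that the Hardy--Littlewood maximal function of $|\nabla f|^s$ is at least $c(\ell/d)^s$ in $B(x,d)$. On the other hand, by \eqref{cacc},
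$$\mu(B(x,d/2))\leq C\ell^qd^{n-p}\leq C\Lambda^{b-p}\ell^{-1}(\ell/d)^bd^n .$$
Cover $A_j$ by such balls $B(x,d/2)$, with the balls $B(x,d/10)$ disjoint. The maximal theorem in $L^{b/s}$ gives
$$\mu(A_j)\leq C\Lambda^{b-p}\int_{\{\ell<G<2\ell\}}\frac{|\nabla G|^b}{G}\dd x .$$
Sum over $j\leq l$, and use \eqref{energy} with $\theta=1/l$.
\end{proof}

\begin{lemma}\label{lem_near}
Let $E\subset K$ be a Borel set on which $r^{1-n}\mu(B(x,r))\to0$ uniformly as $r\to0$. Suppose that $G$ has Lebesgue value $0$ at every point of $E$. Then $\mu(E\cap\{d_j\leq\Lambda2^{-j}\})\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Put $\ell:=2^{-j}$, $f:=(\ell-G)_+$ and $\rho_i:=3\Lambda\ell\,2^{-i}$. Let $x\in E$ with $d_j(x)\leq\Lambda\ell$. Lemma~\ref{lem_poinc} bounds the mean of $f$ over $B(x,\Lambda\ell)$. Since $f$ has Lebesgue value $\ell$ at $x$, Poincar\'e's inequality and telescoping give
$$\ell\leq C\sum_{i\geq0}\rho_i\Big(\rho_i^{-n}\int_{B(x,\rho_i)}|\nabla f|^p\dd y\Big)^{1/p}.$$
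Hence $\int_{B(x,\rho)}|\nabla f|^p\geq c_\Lambda\ell\rho^{n-1}$ for some $\rho=\rho(x)\leq3\Lambda\ell$. Select disjoint balls $B(x,\rho(x))$ whose fivefold enlargements cover the set in question. By the coarea formula \eqref{flux}, $\sum\rho(x)^{n-1}\leq C_\Lambda$. The lemma now follows from the hypothesis on $E$.
\end{proof}

We claim that $\mu$ satisfies \eqref{density}. Suppose not. Quasievery point of $K$ is a Lebesgue point of $G$ with value $0$. So Egorov's theorem gives a set $E$ as in Lemma~\ref{lem_near} with $\mu(E)>0$.

Let $x\in E$ with $d_l(x)\geq2^{-l}$. Since $d_0(x)\leq8$ and $d_j(x)$ is nonincreasing in $j$, at most $1+l/3$ indices $j\leq l$ satisfy $d_{j-1}(x)>8d_j(x)$. For each of the other indices, either $x\in A_j$ or $d_j(x)\leq\Lambda2^{-j}$. Integrating over these $x$ and using the two lemmas, we obtain
$$\Big(\frac{2l}3-1\Big)\big(\mu(E)-o(1)\big)\leq C\Lambda^{b-p}\,l+o(l)\qquad\text{as }l\to\infty .$$
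Thus $\mu(E)\leq C\Lambda^{b-p}$ for every $\Lambda\geq1$. Since $b<p$, this is a contradiction, and the claim is proved.

\subsection{The general case}
Let $u$ be as in Theorem~\ref{thm_main}. It is a subsolution in $B$, so it is locally bounded. The assertion is local. After a translation and rescaling, we may assume that $\overline{B_6}\subset B$ and $u\leq1$ near $\overline{B_6}$, and prove \eqref{density} on $K:=\overline{B_{1/2}}\setminus\Omega$.

Let $G$ and $\mu$ be as above. By comparison $u\leq G$, and $u=G=0$ quasieverywhere on $K$. We recall the standard argument showing that $\mu_u\leq\mu$ on $K$. For $\eta>0$ put $\xi:=(1-(G-u)/\eta)_+$, and let $0\leq\varphi\in C_0^\infty(B_6)$. By the monotonicity of the $p$-Laplacian,
$$\int\varphi\xi\dd\mu-\int\varphi\xi\dd\mu_u\geq-\int\xi\big(|\nabla G|^{p-2}\nabla G-|\nabla u|^{p-2}\nabla u\big)\cdot\nabla\varphi\dd x .$$
The right side tends to $0$ as $\eta\to0$, because $\nabla G=\nabla u$ a.e.\ on $\{G=u\}$. Since $0\leq\xi\leq1$ and $\xi=1$ quasieverywhere on $K$, we get $\mu_u|_K\leq\mu$.

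So $\mu_u|_K$ has a density with respect to $\mu$, which is positive $\mu_u$-almost everywhere on $K$. By Besicovitch's differentiation theorem, \eqref{density} passes from $\mu$ to $\mu_u$. Finally, the set where a Radon measure has positive upper $(n-1)$-density has $\sigma$-finite $\cH^{n-1}$ measure \cite[Theorem~6.9]{Mat}. Together with Theorem~\ref{thm_ALV} for $p>n$, this proves Conjecture~\ref{conj}. \qed

\appendix
\section{The inequality in one variable}

Here we prove Lemma~\ref{lem_1D}. Write $\Lambda:=|\log\eps|$. The function $\psi$ is nonincreasing, $\psi(0)\leq8\psi(\eps)$, and
\begin{equation}\label{psifacts}
t^2\psi\geq1\ \text{ on }[\eps,2\tau],\qquad8t^3\psi\geq1\ \text{ on }[\sigma,2\tau],\qquad\psi\leq C_\sigma(\eps+t)^{-2}.
\end{equation}
Recall that $\gamma$ is comparable to $\eps\Lambda$ for fixed $\sigma$. Since $\beta\leq\eps$, we may assume that $\beta\leq\gamma/(4n^2)$. We have $(b-1)h=(N-\gamma)k$, so integration by parts gives
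\begin{equation}\label{parts}
E=(1+sh-s)\psi(s)X(s)^N+\int_0^s\psi\big[(\theta-\gamma k)X^N+Nk(1-\beta k)tX^{N-1}\big]\dd t .
\end{equation}
The choice \eqref{defb} of $\gamma$ means that
\begin{equation}\label{cancel}
\int_0^\infty(Nt-\gamma)\psi\dd t=0 .
\end{equation}

\subsection{The case $k\geq0$}
We may assume that $s\leq4\tau$. Put
$$Z:=\psi(s)X(s)^{N+1},\qquad Y:=k^2X(s)^{N-1}.$$
Then $s^2\psi(s)Y\leq Z$. If $s>2\tau$, then $Y\leq CR$.

We first show that
\begin{equation}\label{tail}
\int_0^s(Nt-\gamma)\psi\dd t\geq-\tfrac14s\psi(s).
\end{equation}
For $s\leq\eps$, the left side is at least $-8\gamma s\psi(s)$. For $s\geq\eps$, it is at least $-N\int_s^{4\tau}t\psi\dd t$ by \eqref{cancel}, and $\int_s^{4\tau}t\psi\dd t\leq20\tau s\psi(s)$. Indeed, for $s\leq2\tau$ we have $t^2\psi(t)\leq5s^2\psi(s)$ when $t\geq s$, and for $s>2\tau$ we use monotonicity. This proves \eqref{tail}.

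Next, $1+sh-s\geq\frac34X(s)$, $X^N-1\leq NtkX^{N-1}$, and, since $N\geq2$, $X^{N-1}-1\geq tkX^{N-2}$. So \eqref{parts} and \eqref{tail} give
$$E\geq\frac Z2+\theta\int_0^s\psi\dd t+Nk^2\int_0^st^2\psi X^{N-2}\dd t-2N\gamma Y\int_0^st\psi\dd t .$$
We have $\int_0^st\psi\dd t\leq C_\sigma\Lambda$. For $s\leq2\tau$ we also have $\int_0^st\psi\dd t\leq C_\sigma\Lambda s^2\psi(s)$. Since $\gamma\Lambda\to0$ as $\eps\to0$, the last term is at most $Z/4+CR$ in absolute value. Thus
\begin{equation}\label{pos}
E+CR\geq\frac Z4+\theta\int_0^s\psi\dd t+Nk^2\int_0^st^2\psi X^{N-2}\dd t .
\end{equation}
The right side is at least $c\theta$. Writing $X^{N-1}=X^{N-2}+tkX^{N-2}$ and using \eqref{psifacts}, we find
$$\Gamma\leq8Nk^2\int_0^st^2\psi X^{N-2}\dd t+NY\one_{\{s\geq\sigma\}}+8Z .$$
For $s\geq\sigma$ we have $Y\leq Z+CR$. So \eqref{oneD} follows from \eqref{pos}.

\subsection{The case $k<0$}
Put $\xi:=-k$, and let $E_\infty$ be the value of $E$ at $s=1/\xi$. We have $-P\geq|\psi'|/2$ if $t\leq2\tau$, by \eqref{mono}, and also if $\xi\leq1$. In the remaining case $|P|X^N\leq C$. Hence
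\begin{equation}\label{neg}
E\geq E_\infty+\frac12\int_{\min(s,2\tau)}^{2\tau}|\psi'|X^N\dd t-C\one_{\{\xi>1\}} .
\end{equation}

Suppose first that $\xi\geq4n^2/\gamma$. Then $s<\sigma$, so $\Gamma=0$. As $\psi$ and $X$ are both nonincreasing, $\int\psi X^N\dd t\geq\frac1n\int_0^{1/\xi}\psi\dd t$. Also $N(1+\beta\xi)t\leq\gamma/(2n)$ for $t\leq1/\xi$. By \eqref{parts} and \eqref{psifacts},
$$E_\infty\geq\frac{\gamma\xi}{2n}\int_0^{1/\xi}\psi\dd t\geq\frac{\gamma\psi(\gamma)}{2n}\geq\frac1{2n\gamma}.$$
For small $\eps$, this and \eqref{neg} give \eqref{oneD}.

Now let $\xi\leq4n^2/\gamma$. Put $z(t):=1-X=\min(1,t\xi)$ and $I:=\xi\int_0^\infty t\psi z\dd t$. By \eqref{parts} and \eqref{cancel},
\begin{align*}
E_\infty-\theta\int\psi X^N\dd t&=\xi\int\psi\big[Nt(1-X^{N-1})-\gamma(1-X^N)-N\beta t\xi X^{N-1}\big]\dd t\\
&\geq N\xi\int\psi\,(t-2\gamma)z\dd t .
\end{align*}
We claim that $4\gamma\int\psi z\dd t\leq\int t\psi z\dd t$ for small $\eps$. If $\xi\leq\eps^{-1/2}$, the left side is at most $C_\sigma\eps^{1/2}\Lambda^2\min(\xi,1)$, and the right side is at least $c\min(\xi,1)$. If $\xi>\eps^{-1/2}$, the right side is at least $c\Lambda$, and the left side is at most
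$$16n^2\int_0^\gamma t\psi\dd t+4\gamma\int_\gamma^\infty\psi\dd t\leq C_\sigma\log\Lambda .$$
This proves the claim. Therefore
\begin{equation}\label{Einf}
E_\infty\geq\theta\int\psi X^N\dd t+\frac I2 .
\end{equation}

If $\xi<1$, the first term in \eqref{Einf} is at least $c\theta$. If $\xi\geq1$, then $I\geq\int t^2\psi\dd t\geq\frac18\log(2\tau/\sigma)$. For small $\sigma$ this controls $\theta$, $|\log\sigma|$ and the last term of \eqref{neg}.

It remains to bound $\Gamma$. By \eqref{psifacts}, its integral term is at most $8NI$. Its other term vanishes unless $\sigma\leq s\leq\tau$, and is then at most $s^{-2}$. If $s\xi\geq1/4$, integration over $[s,2s]$ gives $I\geq cs^{-2}$. If $s\xi<1/4$, then
$$\int_s^{2s}|\psi'|X^N\dd t\geq2^{-N}\big(\psi(s)-\psi(2s)\big)\geq cs^{-2}.$$
So \eqref{oneD} follows from \eqref{neg} and \eqref{Einf}. \qed

\end{document}
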